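\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\def\R{\mathbb{R}}
\def\pa{\partial}
\def\les{\lesssim}
\def\cS{\mathcal{S}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cF{\mathcal{F}}
\def\vt{\vartheta}
\def\bh{\mathbf{h}}

\newtheorem{thm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{remark}{Remark}
\allowdisplaybreaks

\begin{document}

\title{Modified wave operators for defocusing semilinear\\ wave equations in $\mathbb{R}^{1+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every power $p>1$ we construct real finite energy solutions of the one-dimensional defocusing wave equation with prescribed behavior as $t\to+\infty$. They are parametrized by two entire functions. Each one converges in the energy norm to an anharmonic oscillation modulated by an expanding relativistic fluid flow. This answers, for an infinite dimensional family of solutions, the question of Lindblad and Tao of what such waves scatter to. The solutions decay exactly like $(t\sqrt{\log t})^{-1/(p+1)}$, and they show that the weights in the flux estimates of Wei and Yang are optimal.

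The proof is a Cauchy--Kovalevskaya argument from infinity, on complex discs that grow faster than the light cone. A change of variables which fixes the zeros of the solution makes it applicable to non-analytic powers.
\end{abstract}

\section{Introduction}
We are concerned with the long time behavior of real valued solutions to
\begin{equation}\label{eq:NLW}
\Box\phi=-\pa_t^2\phi+\pa_x^2\phi=f(\phi),\qquad f(\phi)=|\phi|^{p-1}\phi,
\end{equation}
in $\R^{1+1}$, where $p>1$. We write $u=t-x$, $v=t+x$ and
\[
e[\phi]=\frac12\phi_t^2+\frac12\phi_x^2+\frac{|\phi|^{p+1}}{p+1},\qquad
\mathcal{E}_1[\phi]=\int_\R(1+|x|)\,e[\phi](0,x)\,dx .
\]

Solutions of finite energy are global. Lindblad and Tao \cite{LT} proved that their $L^\infty$ norm tends to zero on average, so they do not approach free waves. Wei and Yang \cite{WY} removed the averaging. When $\mathcal{E}_1[\phi]<\infty$ they obtained the rate $t^{-(p-1)/((p+1)^2+4)}$ and the exterior estimate
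\begin{equation}\label{eq:WYext}
|\phi(t,x)|\le C(1+t+|x|)^{-\frac1{p+3}}(1+|x|-t)^{-\frac1{p+3}},\qquad |x|\ge t\ge0 .
\end{equation}
Their interior estimates come from the flux bound along outgoing rays
\begin{equation}\label{eq:WYflux}
\sup_{u\ge0}\ (1+u)^{\beta}\int_0^\infty(1+v)^{\alpha-1}|\phi|^{p+1}dv<\infty,
\end{equation}
for $\frac12\le\alpha<1$ and $(\alpha^{-1}-1)(\beta^{-1}-1)=4(p+1)^{-2}$. Shen \cite{Shen} showed that the energy eventually travels at almost the speed of light. He conjectured that all of it nevertheless enters every forward light cone.

None of these results identifies a profile. Lindblad and Tao asked what the solutions scatter to, and the question is raised again in \cite{WY}. They suggested nonlinear geometric optics as a tool, while pointing out that the weak decay would make it very hard to justify. To our knowledge the asymptotic form of no nonzero finite energy solution has been determined. We determine it for a family depending on two free functions.

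To describe the profiles, let $Z$ be the solution of
\[
Z''+f(Z)=0,\qquad Z(0)=0,\quad Z'(0)=1,
\]
and let $\omega$ be its half period, so that $Z(\tau+\omega)=-Z(\tau)$. A modulated wave $AZ(S)$ solves \eqref{eq:NLW} up to the error $Z(S)\Box A$ when
\begin{equation}\label{eq:Whitham}
S_t^2-S_x^2=A^{p-1},\qquad \pa_t(A^2S_t)=\pa_x(A^2S_x).
\end{equation}
These are Whitham's equations \cite{Wh}. They describe a relativistic perfect fluid with sound speed $c$, where from now on
\[
c=\sqrt{\frac{p-1}{p+3}},\qquad \kappa=\frac{p-1}{4}.
\]

By \emph{scattering data} we mean a pair of entire functions $g=\sum g_nz^n$ and $k=\sum k_nz^n$ with real coefficients, such that $g$ has no zeros and $g(0)>0$. Let $H_n$ be the monic Hermite polynomials for the weight $e^{-y^2/2}$, let $B(r)=e^{-r^2/2}\int_0^re^{s^2/2}ds$, and put
\begin{equation}\label{eq:Theta}
\Theta(r,y)=\sum_{n\ge0}\frac{1}{n!}\Big((-1)^ng_n\,e^{r^2/2}B^{(n)}(r)+k_nH_n(r)\Big)H_n(y).
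\end{equation}
With $\varpi=c(\Theta_y\,dr+\Theta_r\,dy)$ and $E_\pm=\exp\big(\frac\kappa2(r^2+y^2)\pm\frac\kappa c ry\big)$, define
\begin{equation}\label{eq:hodo}
dv=E_+(d\Theta+\varpi),\quad du=E_-(d\Theta-\varpi),\quad A=e^{-(r^2+y^2)/4},\quad S=\Theta,
\end{equation}
and $u=v=0$ at $r=y=0$. We show in Section \ref{sec:pre} that this defines a solution $(A,S)$ of \eqref{eq:Whitham} in the future of a Cauchy curve. For example, $g=1$ and $k=0$ give
\begin{equation}\label{eq:example}
t\pm x=c\int_0^{r/c\pm y}e^{\kappa s^2/2}ds,\qquad A=e^{-(r^2+y^2)/4},\qquad S=\int_0^re^{s^2/2}ds .
\end{equation}

Our main result is that every such profile is attained.

\begin{thm}\label{thm:wave}
Let $p>1$, let $(g,k)$ be scattering data, and set $\phi_+=AZ(S)$. Then \eqref{eq:NLW} has a real solution $\phi\in C^2(\R^{1+1})$ with $\mathcal{E}_1[\phi]<\infty$ and the following properties.
\begin{itemize}
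\item For each $R\ge0$, in the region $|x|\le t+R$ with $t$ large, we have $S\ge t^{\frac1{p+3}-o(1)}$ and
\begin{equation}\label{eq:main}
|\phi-\phi_+|\le \frac{CA}{S},\qquad |(\pa_t\pm\pa_x)(\phi-\phi_+)|\le \frac{CA}{S}\,(\pa_t\pm\pa_x)S .
\end{equation}
\item The solution scatters to $\phi_+$ in the energy norm:
\begin{equation}\label{eq:scatter}
\lim_{t\to+\infty}\Big(\int_{|x|\le t}e[\phi-\phi_+]\,dx+\int_{|x|\ge t}e[\phi]\,dx\Big)=0 .
\end{equation}
\end{itemize}
Moreover, if one solution satisfies \eqref{eq:main} for two pairs of scattering data, then $g_1=g_2$ and $k_1-k_2$ is a constant in $2\omega\mathbb{Z}$.
\end{thm}

Because the profile is explicit, we can read off exact rates and test the known estimates against them.

\begin{thm}\label{thm:rates}
The solutions constructed in Theorem \ref{thm:wave} have the following properties.
\begin{itemize}
\item As $t\to+\infty$,
\[
\|\phi(t)\|_{L^\infty_x(\R)}\asymp\big(t\sqrt{\log t}\big)^{-\frac1{p+1}} .
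\]
In each cone $|x|\le\delta t$ with $\delta<1$ the amplitude satisfies $A\asymp(t\sqrt{\log t})^{-\frac2{p+3}}$.
\item For every $\delta>0$ there is $N$ such that, for all large $t$, the energy outside the set
\[
\Big\{|x|<t:\ \Big|\log(t-|x|)-\frac{4}{(p+1)^2}\log t\Big|\le N\sqrt{\log t}\Big\}
\]
is at most $\delta$.
\item The bound \eqref{eq:WYflux} fails whenever $0<\alpha,\beta<1$ and $(\alpha^{-1}-1)(\beta^{-1}-1)<4(p+1)^{-2}$.
\end{itemize}
\end{thm}

\begin{remark}
There is no smallness assumption. The scaling $\phi\mapsto\mu^{2/(p-1)}\phi(\mu t,\mu x)$ also produces such solutions with $\mathcal{E}_1$ arbitrarily small, so the profile stays fully nonlinear for small data. This differs from long range scattering for the cubic Schr\"odinger and Klein--Gordon equations \cite{Oz,LS}, where the profile is a linear wave with a corrected phase.
\end{remark}

\begin{remark}
Theorem \ref{thm:rates} shows that the relation between $\alpha$ and $\beta$ found in \cite{WY} is optimal, and that no decay estimate for the class $\mathcal{E}_1<\infty$ can have an exponent above $\frac1{p+1}$. It also verifies Shen's conjecture for these solutions, with the precise lag behind the light cone.
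\end{remark}

\begin{remark}
Theorem \ref{thm:wave} is an existence theorem. We do not prove that $\phi$ is the only solution with profile $\phi_+$, nor asymptotic completeness. By \eqref{eq:main}, no solution with compactly supported data is among those constructed. We expect, but do not prove, that our solutions are unstable under general smooth perturbations.
\end{remark}

The formal expansion behind $\phi_+$ is due to Whitham \cite{Wh} and Luke \cite{Luke}. The flow \eqref{eq:example} is the harmonic flow of Bialas, Janik and Peschanski \cite{BJP}, a relative of Landau's expansion into vacuum \cite{Lan}. The hodograph method for this fluid is Khalatnikov's \cite{Kh}, and Peschanski and Saridakis \cite{PS} used it to generate an infinite family of exact flows from the harmonic ones. Justifications of Whitham's equations such as \cite{DS,BKZ} cover a bounded interval of the slow time.

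The main obstacle for real solutions was identified by Lebeau \cite{Leb}. Linearizing at a modulated wave gives a Hill equation with unstable frequencies. Perturbations may then grow exponentially in $S$, while each step of the formal expansion gains only a factor $S^{-1}$. The work closest to ours in method is that of Shao, Wei and Zhang \cite{SWZ}. They overcome this instability to prove finite time blow-up in dimensions $d\ge4$ for large odd $p$, starting from a self-similar implosion. The normalization $\phi=A\Phi$ with the phase as time, the correction of the phase by an acoustic equation, and the use of a growing radius of analyticity all appear there.

We have to reach $t=+\infty$, control the solution up to spatial infinity, and allow all $p>1$. Two observations make this possible. First, the flows \eqref{eq:hodo} are holomorphic in the particle label $\eta$ on discs of radius $K\sqrt{2\log S}$ for \emph{every} $K$, whereas light travels only a distance $O(\sqrt{\log S})$ in $\eta$. For large $K$ all spatial derivatives are therefore perturbative. Only the linearized oscillator has to be inverted, and its Green function grows just linearly. Second, although $f$ need not be analytic at $0$, the map $\Phi\mapsto f(\Phi)$ is analytic on functions near $Z$ that have the same zeros as $Z$. We keep the zeros fixed by making the time coordinate part of the unknown.

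\section{Preliminary and the modulated waves}\label{sec:pre}
Implicit constants may depend on $p$, on $(g,k)$ and on parameters already fixed.

\subsection{The oscillator}
We have $Z\in C^3$ and $Z'^2+\frac2{p+1}|Z|^{p+1}=1$. The operator $L=\pa_\tau^2+f'(Z)$ satisfies
\begin{equation}\label{eq:L}
LZ'=0,\qquad LY=0\quad\text{for }Y=\tau Z'+\tfrac2{p-1}Z,\qquad LZ=-(p-1)Z''.
\end{equation}
Let $X_0$ be the space of continuous functions with $F(\tau+\omega)=-F(\tau)$. Let $X_2$ consist of the $C^2$ functions in $X_0$ that vanish at $0$, with the $C^2$ norm. Let $P$ be the $L^2(0,\omega)$ orthogonal projection onto $Z'$.

\begin{Lem}\label{lem:osc}
The operator $L$ has a bounded right inverse $L^{-1}:X_0\cap\ker P\to X_2$. There is also a kernel $G$ such that $h(\theta)=\int_\theta^\infty G(\theta,\theta')F(\theta')d\theta'$ solves $Lh=F$ for continuous $F$ with $\int^\infty\theta|F|d\theta<\infty$, and such that for some $C_0=C_0(p)$
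\begin{equation}\label{eq:G}
|G|\le C_0(\theta'-\theta),\qquad |\pa_\theta G|\le C_0(1+\theta'-\theta),\qquad \theta'\ge\theta .
\end{equation}
\end{Lem}
\begin{proof}
Since $Y(0)=0$ and $Y(\omega)=-\omega\neq0$, the problem $L\Psi=F$, $\Psi(0)=\Psi(\omega)=0$ is uniquely solvable. Integration by parts gives $\int_0^\omega FZ'=-\Psi'(\omega)-\Psi'(0)$. So if $PF=0$, the antiperiodic extension of $\Psi$ lies in $X_2$.

The Wronskian of $Z'$ and $Y$ is $\frac{p+1}{p-1}$, and variation of constants gives
\[
G=\tfrac{p-1}{p+1}(\theta'-\theta)Z'(\theta)Z'(\theta')+\tfrac2{p+1}\big(Z'(\theta)Z(\theta')-Z(\theta)Z'(\theta')\big).
\]
The last bracket is Lipschitz and vanishes on the diagonal, so \eqref{eq:G} follows.
\end{proof}

\subsection{The fluid flows}
\begin{Lem}\label{lem:Theta}
The series \eqref{eq:Theta} defines an entire solution of
\begin{equation}\label{eq:lin}
\Theta_{rr}-r\Theta_r=\Theta_{yy}-y\Theta_y .
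\end{equation}
The terms containing $k$ have absolute sum $O(e^{\delta(|r|^2+|y|^2)})$ for every $\delta>0$. For every $K$, uniformly in $|\mathrm{Im}\,r|\le1$ and $|y|\le K|r|$ as $\mathrm{Re}\,r\to+\infty$,
\begin{equation}\label{eq:asym}
\Theta=\frac{e^{r^2/2}}{r}\big(g(y/r)+o(1)\big),\quad \Theta_r=e^{r^2/2}\big(g(y/r)+o(1)\big),\quad q:=\frac{\Theta_y}{\Theta_r}=O(r^{-2}).
\end{equation}
\end{Lem}
\begin{proof}
The function $H_n$ solves $H''-rH'=-nH$. So does $e^{r^2/2}B^{(n)}$, because $B'+rB=1$. Hence each term solves \eqref{eq:lin}.

From $H_n(y)=(2\pi)^{-1/2}\int(y+is)^ne^{-s^2/2}ds$ we get $|H_n(y)|\le(|y|+\sqrt n)^n$. For $|r|,|y|\le b$ and $0<\delta\le1$ this gives
\[
\frac{|H_n(r)H_n(y)|}{n!}\le\frac{2^n(b^2+n)^n}{n!}\le(2e/\delta)^ne^{\delta b^2},
\]
which bounds the terms containing $k$.

Put $B_n=(-1)^nB^{(n)}/n!$. The formula $B(r)=\int_0^\infty e^{-s^2/2}\sin(rs)\,ds$ shows that $|B(r)|\les e^{(\mathrm{Im}\,r)^2/2}$. It is classical that $rB(r)\to1$ in $|\arg r|\le\pi/5$. Cauchy's formula on circles of radius $\sqrt n$ gives $|B_n(r)|\le C^nn^{-n/2}$ on horizontal strips, so the series converges locally uniformly. For $|\mathrm{Im}\,r|\le2$ and $\mathrm{Re}\,r$ large, circles of radius $|r|/3$ give $|r^{n+1}B_n(r)|\les3^n$ and $r^{n+1}B_n(r)\to1$. Use the first bound when $\sqrt n>|r|$ and the second otherwise. For $|y|\le K|r|$ we find
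\[
|rB_n(r)H_n(y)|\le C^{n+1},\qquad rB_n(r)H_n(y)-(y/r)^n\to0 .
\]
Dominated convergence proves the first formula of \eqref{eq:asym} in $|\mathrm{Im}\,r|\le2$.

As $g$ has no zeros, $\Gamma=\log(re^{-r^2/2}\Theta)$ is bounded and holomorphic there. Since $K$ is arbitrary, Cauchy's estimates give $\Gamma_r=O(1)$ and $\Gamma_y=O(r^{-1})$. The other two formulas follow.
\end{proof}

Define
\[
U=\frac rc-y,\qquad V=\frac rc+y,\qquad \xi_\pm=r\pm\frac yc .
\]
The relation $\kappa/c^2=1+\kappa$ gives
\begin{equation}\label{eq:id}
E_+e^{\frac{r^2}2}=e^{\frac\kappa2V^2},\quad E_-e^{\frac{r^2}2}=e^{\frac\kappa2U^2},\quad E_\pm e^{\frac{y^2}2}=e^{\frac\kappa2\xi_\pm^2},\quad E_+E_-=A^{1-p}.
\end{equation}
With $\mathcal{L}\Theta=\Theta_{rr}-r\Theta_r-\Theta_{yy}+y\Theta_y$, the same relation gives
\[
d\big(E_\pm(d\Theta\pm\varpi)\big)=\pm cE_\pm\,\mathcal{L}\Theta\,dr\wedge dy,\qquad d(A^2\varpi)=cA^2\mathcal{L}\Theta\,dr\wedge dy .
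\]
All three forms are thus closed, and \eqref{eq:hodo} defines $u$ and $v$. Wherever $(u,v)$ are coordinates,
\begin{equation}\label{eq:Suv}
S_v=\frac1{2E_+},\qquad S_u=\frac1{2E_-},\qquad \varpi=S_v\,dv-S_u\,du,
\end{equation}
and \eqref{eq:Whitham} follows.

Fix $\varepsilon\in(0,c/2)$ so small that
\begin{equation}\label{eq:sigma}
\sigma:=\Big(\frac{c-\varepsilon}{c+\varepsilon}\Big)^2>\frac2{p+1},
\end{equation}
and let $\cR=\{(r,y)\in\R^2:r\ge\sqrt{r_0^2+\varepsilon^2y^2}\}$.

\begin{Lem}\label{lem:geom}
For large $r_0$, the map $(r,y)\mapsto(u,v)$ sends $\pa\cR$ onto a spacelike curve $\Sigma$ along which $u$ and $v$ each run through $\R$. It sends $\cR$ diffeomorphically onto the future of $\Sigma$. On $\cR$,
\begin{equation}\label{eq:uv}
1+|u|\asymp\frac{e^{\kappa U^2/2}}{1+|U|},\qquad 1+|v|\asymp\frac{e^{\kappa V^2/2}}{1+|V|},
\end{equation}
and $u$, $v$ have the signs of $U$, $V$ respectively when these are large.
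\end{Lem}
\begin{proof}
We have
\begin{equation}\label{eq:dudv}
dv=E_+\Theta_r\big((1+cq)dr+(c+q)dy\big),\qquad du=E_-\Theta_r\big((1-cq)dr-(c-q)dy\big),
\end{equation}
where $E_+\Theta_r\asymp e^{\kappa V^2/2}$, $E_-\Theta_r\asymp e^{\kappa U^2/2}$ and $q=O(r^{-2})$. So the map is a local diffeomorphism. Along $\pa\cR$ we have $|dr/dy|\le c/2$. Hence $dV\asymp dy\asymp-dU$, $dv\asymp e^{\kappa V^2/2}dV$ and $du\asymp e^{\kappa U^2/2}dU$ there. This proves all the claims on the boundary.

The level curves of $v$ satisfy $dy/dr=-1/c+O(r^{-2})$. Each point of $\cR$ lies on exactly one such curve, which starts at a boundary point $(r',y')$ and stays in $\cR$ for $r\ge r'$. Along it $u$ increases to $+\infty$. The map is therefore a bijection onto the future of $\Sigma$. On the same curve $dV=O(r^{-2})dr$, so $V=V'+O(1/r')$, where $V'$ is the initial value. Since $|V'|\les r'$, we get $V^2=V'^2+O(1)$. Thus the claims on $v$ pass from the boundary to $\cR$. The argument for $u$ is the same.
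\end{proof}

For large $t$ the region $|x|\le t+R$ lies in the future of $\Sigma$. There $\min(U,V)\ge-C$ and $\frac\kappa2\max(U,V)^2\sim\log t$. Since $r=\frac c2(U+V)$ and $\log S\sim r^2/2$, we obtain the bound $S\ge t^{\frac1{p+3}-o(1)}$ of Theorem \ref{thm:wave}.

\subsection{The equation in comoving coordinates}
Put $\lambda(\theta)=\sqrt{2\log\theta}$ and $\ell_0(\theta)=\theta\lambda(\theta)$, and consider the complex domains
\[
\Omega(K,\delta,\theta_0)=\big\{(\theta,\eta):\ |\theta|>\theta_0,\ |\arg\theta|<\delta,\ |\eta|<K\lambda(|\theta|)\big\}.
\]
Below, $o(1)$ is uniform in $\eta$ as $|\theta|\to\infty$, and integrals from $\theta$ to $\infty$ are taken along rays.

\begin{Lem}\label{lem:coord}
For every $K$ there are holomorphic functions $r=\lambda(\theta)+o(1)$ and $y=\eta+o(1)$ on some $\Omega(K,1,\theta_0)$, real for real arguments, such that $y_\eta=1+o(1)$ and
\[
\Theta(r,y)=\theta,\qquad \varpi=\ell\,d\eta,\qquad \ell=c\,\ell_0(1+o(1)),\qquad A^2\ell=c\,g(0)e^{-\eta^2/2}.
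\]
\end{Lem}
\begin{proof}
The equation $\Theta=\theta$ reads $r=\sqrt{2(\log\theta+\log r-\Gamma(r,y))}$. For $|y|<(K+2)\lambda(|\theta|)$, its right side is a contraction of the disc $|r-\lambda(\theta)|\le\frac12$. This determines $r=\lambda(\theta)+o(1)$ as a holomorphic function of $(\theta,y)$. In these variables
\[
\varpi=c\,\Theta_r(1-q^2)(dy+\nu\,d\theta),\qquad \nu=\frac{q}{\Theta_r(1-q^2)}=O(\theta^{-1}\lambda^{-3}),
\]
and $\nu_y=O(\theta^{-1}\lambda^{-4})$ by Cauchy's estimate. Both bounds are integrable at infinity. So the equation
\[
y(\theta,\eta)=\eta+\int_\theta^\infty\nu\big(\theta',y(\theta',\eta)\big)\,d\theta'
\]
is solved by contraction, with $y=\eta+o(1)$ and $y_\eta=1+o(1)$. Then $\varpi=\ell\,d\eta$ with $\ell=c\,\Theta_r(1-q^2)y_\eta$. As $A^2\varpi$ is closed, $A^2\ell$ does not depend on $\theta$. Its value is found by letting $\theta\to\infty$ in \eqref{eq:asym}.
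\end{proof}

For large $r_0$ the real $(\theta,\eta)$ are coordinates on $\cR$, and $|\eta|\le2\lambda(\theta)/\varepsilon$ there. By \eqref{eq:hodo},
\begin{equation}\label{eq:frame}
du\,dv=A^{1-p}(d\theta^2-\ell^2d\eta^2),\quad \pa_v=S_v(\pa_\theta+\ell^{-1}\pa_\eta),\quad \pa_u=S_u(\pa_\theta-\ell^{-1}\pa_\eta).
\end{equation}
So \eqref{eq:NLW} becomes $\ell^{-1}(\ell\phi_\theta)_\theta-\ell^{-1}(\ell^{-1}\phi_\eta)_\eta+A^{1-p}f(\phi)=0$. Substitute $\phi=A\Phi$. Since $(A^2\ell)_\theta=0$, no term $\Phi_\theta$ appears, and we get
\begin{equation}\label{eq:Phi}
\Phi_{\theta\theta}+f(\Phi)=a_2\Phi_{\eta\eta}+a_1\Phi_\eta+a_0\Phi,
\end{equation}
where
\[
a_2=\frac1{\ell^{2}},\qquad a_1=-\frac{\eta+2\ell_\eta/\ell}{\ell^2},\qquad a_0=\frac{(A_\eta/\ell)_\eta-(\ell A_\theta)_\theta}{A\ell}.
\]
By Lemma \ref{lem:coord} and Cauchy's estimates, for every $K$ we have on $\Omega(K,\frac12,\theta_0)$
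\begin{equation}\label{eq:coef}
\begin{gathered}
c^2\ell_0^2a_2=1+o(1),\qquad c^2\ell_0^2a_1=-\eta+o(\lambda),\qquad a_0=O(\theta^{-2}),\\
A_\theta/A=O(\theta^{-1}),\qquad A_\eta/(A\ell)=O(\theta^{-1}).
\end{gathered}
\end{equation}

\section{Proof of Theorem \ref{thm:wave}}
Fix $K\ge4/\varepsilon$ with $K^2\ge32C_0c^{-2}$, and write $D=\ell_0^{-1}\pa_\eta$.

\subsection{Weighted analytic norms}
Let $m\ge1$ and $\theta_0\ge m+2$. We consider power series $F=\sum F_n(\theta)\eta^n$. Their coefficients are either continuous on $[\theta_0,\infty)$, or holomorphic on a sector $|\theta|>\theta_0$, $|\arg\theta|<\delta$. With $s=|\theta|$ and $\lambda=\lambda(s)$, put
\[
\varrho=K\lambda,\qquad W_n=s^{-m}\varrho^{-n},\qquad \mu_n=-\frac{W_n'}{W_n}=\frac{m+n\lambda^{-2}}{s},
\]
and define the Banach space norms
\[
\|F\|=\sum_n(1+n)\sup_\theta\frac{|F_n|}{\mu_n^2W_n},\qquad |a|_i=\sum_n(1+n)^i\sup_\theta\varrho^n|a_n|\quad(i=0,1).
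\]
The norm $|\cdot|_0$ is submultiplicative. If $|a|\le C$ on the discs $|\eta|<2\varrho$, then $|a|_0\le|a|_1\le4C$.

\begin{Lem}\label{lem:norm}
We have
\begin{equation}\label{eq:prod}
\|aF\|\le|a|_1\|F\|,\qquad \|aF\|\le m\,|\lambda^2a|_0\|F\| .
\end{equation}
Let $h=\int_\theta^\infty G(\theta,\theta')F(\theta')d\theta'$ with $|G|\le C_G|\theta'-\theta|$, and normalize $C_G\|F\|=1$. Then
\begin{equation}\label{eq:h1}
\|\theta^{-2}h\|\le\frac1{m^2},\quad \|\theta^{-1}Dh\|\le\frac1m,\quad \|D^2h\|\le\frac1{K^2},\quad \|\ell_0^{-2}\eta h_\eta\|\le\frac1{4m},\quad |\theta^mh|_0\le1 .
\end{equation}
On the half line, if also $|\pa_\theta G|\le C_G(1+\theta'-\theta)$, then
\begin{equation}\label{eq:h2}
\|\theta^{-2}h_\theta\|\le\frac2{m^2},\qquad \|\theta^{-1}Dh_\theta\|\le\frac3m,\qquad |\theta^mh_\theta|_0+|\theta^mDh|_0\le3 .
\end{equation}
\end{Lem}
\begin{proof}
Since $\lambda^2\ge2$ and $s\ge m$, we have
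\begin{equation}\label{eq:mu}
\frac ms\le\mu_n\le\frac{m(1+n)}{s},\qquad \frac{n+2}{s\lambda^2}\le\mu_n,\qquad \mu_n\le\mu_{n+1}\le2\mu_n,\qquad \frac{n}{s^2\lambda^2}\le\frac{\mu_n^2}{4m}.
\end{equation}
Let $n\ge n'$. Then $W_n=\varrho^{n'-n}W_{n'}$, and
\[
\frac{1+n}{\mu_n^2}\le\min\big(1+n-n',\ m\lambda^2\big)\,\frac{1+n'}{\mu_{n'}^2}.
\]
For the second entry we used $(1+n)/\mu_n\le s\lambda^2\le m\lambda^2(1+n')/\mu_{n'}$. Both product estimates follow.

Put $\gamma_n=C_G\sup|F_n|/(\mu_n^2W_n)$, so that $\sum(1+n)\gamma_n=1$. Since $\mu_n$ decreases in $s$, we have $\mu_n^2W_n\le W_n''$. Integration gives
\[
|h_n|\le\gamma_nW_n,\qquad |\pa_\theta h_n|\le\gamma_n(1+\mu_n)W_n,
\]
the latter under the additional assumption. Now $|\ell_0|\ge s\lambda$, so \eqref{eq:mu} gives
\begin{gather*}
|(Dh)_n|\le K^{-1}\gamma_{n+1}\mu_nW_n,\qquad |(D^2h)_n|\le K^{-2}\gamma_{n+2}\mu_n^2W_n,\\
|(Dh_\theta)_n|\le K^{-1}\gamma_{n+1}\mu_n(1+2\mu_n)W_n .
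\end{gather*}
Summing in $n$ and using \eqref{eq:mu} once more proves \eqref{eq:h1} and \eqref{eq:h2}.
\end{proof}

We write $F\in\cS^j$ if $F$ is holomorphic and $O(|\theta|^{-j})$ on $\Omega(K',\delta,\theta_0)$ for some $K'>2K$, $\delta>0$ and $\theta_0$, and is real for real arguments. The same definition gives the classes $\cS^j(X_0)$ and $\cS^j(X_2)$ of vector valued functions. By Cauchy's estimates, $\pa_\eta$ preserves $\cS^j$, while $\pa_\theta$ and $D$ map $\cS^j$ to $\cS^{j+1}$. Also $a_0,a_1,a_2\in\cS^2$.

\begin{Lem}\label{lem:acoustic}
For $j\ge1$ and $F\in\cS^{j+2}$ there is $w\in\cS^j$ with
\[
\mathcal{A}w:=c^{-2}w_{\theta\theta}-a_2w_{\eta\eta}-a_1w_\eta=F .
\]
\end{Lem}
\begin{proof}
Use the norms on a sector, with $m=j$ and with some $K''\in(2K,K')$ in place of $K$. Then $\|F\|<\infty$. We seek $w=\int_\theta^\infty(\theta'-\theta)\tilde F(\theta')d\theta'$. By \eqref{eq:coef} the equation becomes
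\[
\tilde F=c^2F+D^2w-\ell_0^{-2}\eta w_\eta+o(1)D^2w+o(1)\theta^{-1}Dw .
\]
By Lemma \ref{lem:norm} with $C_G=1$, the part of the right side that is linear in $\tilde F$ has norm at most $(K'')^{-2}+\frac14+o(1)$. This is less than $1$ for large $\theta_0$. So a solution exists, and $|\theta^jw|_0<\infty$ shows that $w\in\cS^j$.
\end{proof}

\subsection{Approximate solutions}
We introduce a corrected phase $\vt$ by $\theta=\vt+w(\vt,\eta)$, and regard $\Phi$ as a function of $(\vt,\eta)$. A dot denotes $\pa_\vt$. Put $J=1+\dot w$ and $\Pi=\dot\Phi/J$. By the chain rule, \eqref{eq:Phi} is equivalent to $\cN=0$, where
\begin{equation}\label{eq:N}
\cN(w,\Phi)=(1-a_2w_\eta^2)\frac{\dot\Pi}{J}+f(\Phi)-a_2\big(\Phi_{\eta\eta}-\Pi w_{\eta\eta}-2w_\eta\Pi_\eta\big)-a_1\big(\Phi_\eta-\Pi w_\eta\big)-a_0\Phi
\end{equation}
and the $a_i$ are evaluated at $(\vt+w,\eta)$. We only use functions $\Phi$ for which $\Phi/Z$ is continuous and close to $1$. For these we set
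\begin{equation}\label{eq:fext}
f(\Phi)=f(Z)\,(\Phi/Z)^p .
\end{equation}
This is the usual value for real $\Phi$, and it is holomorphic in $\Phi/Z$.

In this subsection $w=w(\vt,\eta)$ is scalar, and $\Phi=\Phi(\tau;\vt,\eta)$ takes values in $X_2$ as a function of the fast variable $\tau$. The dot then stands for $\pa_\tau+\pa_\vt$, so that setting $\tau=\vt$ recovers \eqref{eq:N}. Division by $Z$ is bounded from $X_2$ to $L^\infty$. Hence \eqref{eq:fext} is a holomorphic map from a neighborhood of $Z$ in $X_2$ into $X_0$.

\begin{Prop}\label{prop:app}
For each $j\ge2$ there are $w_j\in\cS^1$ and $\Phi_j\in Z+\cS^2(X_2)$ such that $\cN_j=\cN(w_j,\Phi_j)$ satisfies
\[
\cN_j\in\cS^j(X_0),\qquad P\cN_j\in\cS^{j+1}(X_0).
\]
For $j\ge3$ we have $w_j-w_3\in\cS^2$ and $\Phi_j-\Phi_3\in\cS^3(X_2)$.
\end{Prop}
\begin{proof}
Take $w_2=0$ and $\Phi_2=Z$. Then $\cN_2=-a_0Z$ and $P\cN_2=0$.

Given $(w_j,\Phi_j)$, we add increments $w'\in\cS^{j-1}$ and $\Phi'\in\cS^j(X_2)$. Recall that $\dot\Pi/J=\ddot\Phi/J^2-\dot\Phi\ddot w/J^3$. The functions $J-1$, $\Phi_j-Z$, $\Pi-Z'$ and $a_i$ are all of class $\cS^2$, and $2j\ge j+2$. So modulo $\cS^{j+2}(X_0)$ the expression \eqref{eq:N} changes by
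\[
L\Phi'+2\pa_\tau\pa_\vt\Phi'-2\dot w'Z''-\big(\ddot w'-a_2w'_{\eta\eta}-a_1w'_\eta\big)Z',
\]
with the $a_i$ now evaluated at $(\vt,\eta)$. Choose
\[
\Phi'=\Psi-\tfrac2{p-1}\dot w'Z,\qquad \Psi=-L^{-1}(1-P)\cN_j\in\cS^j(X_2).
\]
By \eqref{eq:L} the terms containing $Z''$ cancel. Since $1+\frac4{p-1}=c^{-2}$, we find
\[
\cN_{j+1}=P\cN_j+2\pa_\tau\pa_\vt\Psi-(\mathcal{A}w')Z'\quad\text{modulo }\cS^{j+2}(X_0).
\]
The first two terms on the right lie in $\cS^{j+1}(X_0)$. By Lemma \ref{lem:acoustic} we can choose $w'\in\cS^{j-1}$ so that $(\mathcal{A}w')Z'$ equals the projection $P$ of their sum. This completes the induction. The last assertion follows from the size of the increments.
\end{proof}

\subsection{The exact solution}
\begin{Prop}\label{prop:exact}
Equation \eqref{eq:Phi} has a real $C^2$ solution, defined for large real $\theta$ and real $|\eta|\le\frac K2\lambda(\theta)$, such that
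\[
\Phi=Z(\theta)+O(\theta^{-1}),\qquad \Phi_\theta=Z'(\theta)+O(\theta^{-1}),\qquad \ell^{-1}\Phi_\eta=O(\theta^{-2}).
\]
\end{Prop}
\begin{proof}
We will choose first an integer $m\ge4$ and then a large $\vt_0$. Let $(w_*,\Phi_*)$ be $(w_{m+2},\Phi_{m+2})$ restricted to $\tau=\vt\in[\vt_0,\infty)$. We use the norms on this half line, with $\vt$ as the variable. We look for a solution of $\cN=0$ of the form
\begin{equation}\label{eq:ansatz}
w=w_*-Z'h,\qquad \Phi=\Phi_*+(1-Z'^2)h,
\end{equation}
where $Z=Z(\vt)$ and $h=h(\vt,\eta)$. Thus near a zero of $Z$ the unknown $h$ displaces the time coordinate and leaves the zero of $\Phi$ in place. Indeed
\[
\Phi/Z=\Phi_*/Z+\tfrac2{p+1}f(Z)h,
\]
so \eqref{eq:fext} is holomorphic in $h$.

\emph{The equation for $h$.} Write \eqref{eq:N} with $D$ in place of $\pa_\eta$. By \eqref{eq:coef} its coefficients become $\ell_0^2a_2=c^{-2}+o(1)$, $\ell_0a_1=O(\vt^{-1})$ and $a_0=O(\vt^{-2})$. Put $\bh=(h,\dot h,Dh)$. Then $\cN$ is an affine function of $\ddot h$, $D\dot h$ and $D^2h$. For a small $\delta_0$, the four coefficients of this affine function are bounded, continuous in $\vt$, and holomorphic in $(\eta,\bh)$ for $|\eta|<2\varrho$ and $|\bh|<\delta_0$.

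These coefficients change by $O(\vt^{-2})$ if $(w_*,\Phi_*)$ is replaced by $(0,Z)$. By the last assertion of Proposition \ref{prop:app}, the constants in these bounds do not depend on $m$, provided $\vt_0$ is large in terms of $m$.

At $(0,Z)$, the linearization of $\dot\Pi/J+f(\Phi)$ in a direction $(w',\Phi')$ is $L(\Phi'-Z'w')$, because $LZ'=0$. For \eqref{eq:ansatz} we have $\Phi'-Z'w'=h$. Hence the linearization of $\cN$ at $(0,Z)$ is
\[
Lh-\ell_0^2a_2D^2h-\ell_0a_1Dh+O(\vt^{-2})h .
\]
In particular the coefficient of $\ddot h$ in $\cN$ is $1+O(\vt^{-2})+O(|\bh|)$. We decrease $\delta_0$, divide by this coefficient, and expand in $\bh$. The equation $\cN=0$ becomes
\begin{equation}\label{eq:h}
Lh=F_0+b_0D^2h+\vt^{-1}b_1Dh+\vt^{-2}\big(b_2h+b_3\dot h+b_4D\dot h\big)+\sum_{i=1}^5Q_i(\bh)\,d_i,
\end{equation}
where $(d_1,\dots,d_5)=(h,\dot h,Dh,D\dot h,D^2h)$. On $|\eta|<2\varrho$ we have
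\[
F_0=O(\vt^{-m-2}),\qquad |b_0|\le2c^{-2},\qquad |b_1|,\dots,|b_4|\le C_1,
\]
with $C_1$ independent of $m$. The $Q_i$ are bounded and holomorphic in $(\eta,\bh)$, and they vanish at $\bh=0$.

\emph{The fixed point.} Let $h=\int_\vt^\infty GF$ with the kernel of Lemma \ref{lem:osc}. Then \eqref{eq:h} is a fixed point equation for $F$. The norm $\|F_0\|$ stays bounded as $\vt_0$ increases. By Lemma \ref{lem:norm}, the terms of \eqref{eq:h} that are linear in $F$ have operator norm at most
\[
8C_0c^{-2}K^{-2}+28\,C_0C_1m^{-1}.
\]
The first term is at most $\frac14$ by the choice of $K$. We fix $m$ so that the second is also at most $\frac14$.

For the nonlinear terms, write $Q_i=\sum_{|\alpha|\ge1}Q_{i,\alpha}\bh^\alpha$. Cauchy's estimates give $|Q_{i,\alpha}|_0\les\delta_0^{-|\alpha|}$. Lemma \ref{lem:norm} gives $|\vt^m\bh|_0\les\|F\|$ and $\|\vt^{-2}d_i\|\les\|F\|$. On any fixed ball, for large $\vt_0$, the second estimate in \eqref{eq:prod} therefore yields
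\[
\|Q_i(\bh)d_i\|\le m\,|\lambda^2\vt^2Q_i(\bh)|_0\,\|\vt^{-2}d_i\|\les\vt_0^{-1}\|F\|^2 .
\]
The same estimates bound the Lipschitz constant of these terms on the ball by $O(\vt_0^{-1})$. So for large $\vt_0$ the right side of \eqref{eq:h} is a contraction of a fixed ball. It preserves series with real coefficients, so its fixed point is real.

\emph{Return to $\theta$.} On $|\eta|\le\frac34\varrho$ the series for $h$ and for its derivatives up to order two converge locally uniformly. So $h$ is $C^2$ there, and $\bh=O(\vt^{-m})$. By \eqref{eq:ansatz} we have $w=O(\vt^{-1})$, while $\dot w$, $Dw$, $D\Phi$, $\Phi-Z(\vt)$ and $\Pi-Z'(\vt)$ are $O(\vt^{-2})$. Thus $(\vt,\eta)\mapsto(\vt+w,\eta)$ is a $C^2$ change of variables whose image contains the stated region. In the variables $(\theta,\eta)$ the derivatives of $\Phi$ are $\Pi$ and $\Phi_\eta-\Pi w_\eta$, and the proposition follows.
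\end{proof}

\subsection{Energy estimates}
Take $r_0$ so large that $\cR$ lies in the region of Proposition \ref{prop:exact}. Then $\phi=A\Phi$ solves \eqref{eq:NLW} in the future of $\Sigma$. By \eqref{eq:frame} and \eqref{eq:coef}, it satisfies there
\begin{equation}\label{eq:star}
\begin{gathered}
\phi=A\big(Z(S)+O(S^{-1})\big),\\
\phi_u=AS_u\big(Z'(S)+O(S^{-1})\big),\qquad \phi_v=AS_v\big(Z'(S)+O(S^{-1})\big).
\end{gathered}
\end{equation}
The same formulas hold for $\phi_+$. This proves \eqref{eq:main}.

For any $C^2$ solution the forms
\[
\cF_-=\phi_u^2\,du-\frac{|\phi|^{p+1}}{2(p+1)}\,dv,\qquad \cF_+=\phi_v^2\,dv-\frac{|\phi|^{p+1}}{2(p+1)}\,du
\]
are closed, and so is $u\cF_-+v\cF_+$. On a slice of constant $t$ we have $|\cF_-|+|\cF_+|=e[\phi]\,dx$.

Solve \eqref{eq:NLW} backward from $\Sigma$. On a characteristic triangle with base on $\Sigma$, the closedness of $\cF_-$ bounds $\int\phi_u^2\,du$ along incoming rays. This bounds $\phi$ on the triangle. So the local $C^2$ solution given by Picard iteration extends to the whole past of $\Sigma$.

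By \eqref{eq:dudv}, a spacelike curve in $\cR$ satisfies $|dr|\le|dy|$. Along it $\xi_\pm$ are monotone, and
\begin{equation}\label{eq:spacelike}
|d\xi_\pm|\asymp|dy|,\quad |\varpi|\asymp e^{r^2/2}|dy|,\quad |du|\les E_-e^{r^2/2}|dy|,\quad |dv|\les E_+e^{r^2/2}|dy| .
\end{equation}
Combining this with \eqref{eq:star}, \eqref{eq:Suv} and \eqref{eq:id}, we find on such a curve
\begin{equation}\label{eq:flux}
|\cF_\pm|\les E_\pm^{-1}e^{-y^2/2}|dy|\asymp e^{-\kappa\xi_\pm^2/2}|d\xi_\pm| .
\end{equation}
By \eqref{eq:uv} and \eqref{eq:id} it follows that
\[
(1+|u|)|\cF_-|+(1+|v|)|\cF_+|\les e^{(r^2-y^2)/2}|dy| .
\]
On $\Sigma$ we have $r^2-y^2=r_0^2-(1-\varepsilon^2)y^2$, so the right side is integrable.

Let $(t_0,0)$ be the point of $\Sigma$ on the time axis. In each of the wedges $\pm x>|t-t_0|$, both $\pa_t$ and the boost about this point are timelike Killing fields. Conservation of their fluxes gives $\int(1+|x|)e[\phi](t_0,x)dx<\infty$. By finite speed of propagation, $\mathcal{E}_1[\phi]<\infty$.

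We turn to \eqref{eq:scatter}. On the slice $|x|\le t$, estimate \eqref{eq:flux} holds for $\phi-\phi_+$ with an extra factor $S^{-2}$. So the first integral in \eqref{eq:scatter} is at most $t^{-\frac2{p+3}+o(1)}$. For the second, put $\chi=\frac2{p+1}=\frac{1-c^2}{1+c^2}$ and note that
\begin{equation}\label{eq:xi}
\xi_-=\frac{U-\chi V}{\sqrt{1-\chi^2}},\qquad \xi_+=\frac{V-\chi U}{\sqrt{1-\chi^2}} .
\end{equation}
For $t\le|x|\le t+R$, one of $U$, $V$ is bounded and the other tends to infinity. Hence $|\xi_\pm|\to\infty$, and by \eqref{eq:flux} the energy in this region tends to zero. The energy in $|x|\ge t+R$ is at most the initial energy in $|x|\ge R$. Letting $R\to\infty$ proves \eqref{eq:scatter}.

\subsection{Recovery of the scattering data}
Suppose that $\phi$ satisfies \eqref{eq:main}, and hence \eqref{eq:star} inside the light cone, for two pairs of data. We distinguish them by the indices $1$ and $2$. We work in the connected set $\mathcal{C}=\{|y_1|\le r_1/2,\ r_1\ge r_*\}$, which lies inside the light cone if $r_*$ is large. Limits are taken as $r_1\to\infty$. By \eqref{eq:star},
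\[
4\phi_u\phi_v+\tfrac2{p+1}|\phi|^{p+1}=A_i^{p+1}\big(1+O(S_i^{-1})\big),\qquad i=1,2 .
\]
So $A_1/A_2-1$ and $Z(S_1)-Z(S_2)$ are $O(S_1^{-1}+S_2^{-1})$. Then $|Z'(S_1)|-|Z'(S_2)|\to0$, and away from zero both $Z'(S_i)$ have the sign of $\phi_v$. Hence $S_1-S_2$ converges to an element of $2\omega\mathbb{Z}$. In particular $r_2=r_1+o(1)$.

Consider the points where $S_1\in\omega\mathbb{Z}$. There $Z'(S_2)=Z'(S_1)+O(S_1^{-1})$ and $|Z'(S_1)|=1$. By \eqref{eq:star} and \eqref{eq:Suv}, the two values of $\log E_\pm$ differ by $O(S_1^{-1})$, and so do the two values of $(r\pm y)^2$. Since $r_1\pm y_1\ge r_1/2$ and $r_2=r_1+o(1)$, we get
\[
(r_2,y_2)=(r_1,y_1)+O\big((r_1S_1)^{-1}\big).
\]
As $|\nabla\Theta_i|\les r_1S_1$, the difference $(\Theta_1-\Theta_2)(r_1,y_1)$ is bounded at these points. Every point of $\mathcal{C}$ is within $O((r_1S_1)^{-1})$ of one of them. So $\Theta_1-\Theta_2$ is bounded on $|y|\le r/2$, $r\ge r_*$.

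By \eqref{eq:asym} and analyticity, $g_1=g_2$. Then $\Theta_1-\Theta_2=O(e^{\delta(r^2+y^2)})$ for all $\delta>0$, by Lemma \ref{lem:Theta}. Integrating it against $H_n(y)e^{-y^2/2}$ shows that $(k_{1,n}-k_{2,n})H_n(r)$ is bounded as $r\to\infty$. Thus $k_1-k_2$ is constant. The two maps \eqref{eq:hodo} then coincide, and this constant is $S_1-S_2\in2\omega\mathbb{Z}$. Theorem \ref{thm:wave} is proved.

\section{Proof for Theorem \ref{thm:rates}}
The reflection $x\mapsto-x$ corresponds to $y\mapsto-y$ and preserves the class of scattering data. For the first two statements we may therefore take $x\ge0$. By \eqref{eq:id} and \eqref{eq:xi},
\begin{equation}\label{eq:A}
A^{p+1}=e^{-\frac\kappa2(V^2+\xi_-^2)}=\exp\Big(-\frac\kappa2\cdot\frac{U^2-2\chi UV+V^2}{1-\chi^2}\Big).
\end{equation}

\subsection{Decay rates and the location of the energy}
At points with $x\ge0$ we have $v\ge t$. In the future of $\Sigma$, \eqref{eq:uv} gives $e^{\kappa V^2/2}\asymp v\sqrt{\log v}$. So by \eqref{eq:A},
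\[
|\phi|\les A\les(t\sqrt{\log t})^{-\frac1{p+1}} .
\]
Along $\Sigma$ we have $U/V\to-\sqrt\sigma$ as $v\to+\infty$, and hence $-u=v^{\sigma+o(1)}$. A point in the past of $\Sigma$ with $x\ge0$ thus satisfies $x-t\ge t^{\sigma-o(1)}$. There \eqref{eq:WYext} gives $|\phi|\le t^{-\frac{1+\sigma}{p+3}+o(1)}$. By \eqref{eq:sigma} we have $\frac{1+\sigma}{p+3}>\frac1{p+1}$, so the upper bound holds everywhere.

For the lower bound, follow a slice of constant large $t$ from $x=0$ to $x=t$. By \eqref{eq:uv} and \eqref{eq:xi}, $\xi_-$ moves from large positive to large negative values. On the part where $|\xi_-|\le1$ we have $A^{p+1}\asymp(t\sqrt{\log t})^{-1}$. On this part $ry\to+\infty$, so $S_v/S_u\to0$, and \eqref{eq:Suv} gives $dS=-(1+o(1))\varpi$. By \eqref{eq:spacelike}, $S$ runs through many periods. So $|Z(S)|$ attains its maximum there, and the lower bound follows from \eqref{eq:star}.

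If $|x|\le\delta t$, then \eqref{eq:uv} shows that $U^2$, $UV$ and $V^2$ all equal $\frac2\kappa\log(t\sqrt{\log t})+O(1)$. Since $\frac{2}{1+\chi}=\frac{2(p+1)}{p+3}$, formula \eqref{eq:A} gives $A\asymp(t\sqrt{\log t})^{-\frac2{p+3}}$.

By \eqref{eq:scatter} and \eqref{eq:flux}, if $N'$ is large then for large $t$ all but $\delta$ of the energy lies in the part of $|x|\le t$ where $|\xi_-|\le N'$ or $|\xi_+|\le N'$. In the first case $U=\chi V+O(N')$. So $x>0$ and $v\asymp t$, and \eqref{eq:uv} gives
\[
\log(t-x)=\tfrac\kappa2\chi^2V^2+O(N'V)=\chi^2\log t+O\big(N'\sqrt{\log t}\big).
\]
The second case is the reflection of the first. As $\chi^2=4(p+1)^{-2}$, the second statement follows.

\subsection{Optimality of the weights}
Consider the quadratic form
\[
\mathcal{Q}(U,V)=\beta U^2+\alpha V^2-\frac{U^2-2\chi UV+V^2}{1-\chi^2}.
\]
It is positive at some point $(U_1,V_1)$ with $U_1,V_1>0$ exactly when
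\[
\big(1-\alpha(1-\chi^2)\big)\big(1-\beta(1-\chi^2)\big)<\chi^2 .
\]
This is equivalent to $(1-\alpha)(1-\beta)<\chi^2\alpha\beta$, which is our assumption. At the points $(U,V)=n(U_1,V_1)$, formulas \eqref{eq:uv} and \eqref{eq:A} give
\[
\log\big(u^\beta v^\alpha A^{p+1}\big)=\tfrac\kappa2n^2\mathcal{Q}(U_1,V_1)+O(\log n)\to+\infty .
\]
Follow the outgoing ray from such a point until $S$ has doubled. By \eqref{eq:asym}, $r$ and $y$ change by $O(1/r)$ along the way. So $A$, $E_+$ and $v$ change by bounded factors. On this segment $dv=2E_+dS$ and $E_+S\asymp e^{\kappa V^2/2}/r\asymp v$. Since $|Z|^{p+1}$ has positive mean, \eqref{eq:star} yields
\[
(1+u)^\beta\int(1+v)^{\alpha-1}|\phi|^{p+1}dv\gtrsim u^\beta v^\alpha A^{p+1}\to\infty .
\]
Thus \eqref{eq:WYflux} fails, and Theorem \ref{thm:rates} is proved.

\end{document}
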